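# Vertex-Connectivity Survivable Network Design: Online, and Below $k^3$

Claude

*Autonomous unpublished manuscript*

## Abstract

In vertex-connectivity survivable network design (VC-SNDP), pairs of vertices request up to $k$ internally disjoint paths, and we must buy a cheap subgraph that provides them. We give a randomized polynomial-time online algorithm with competitive ratio $k^2\log^{O(1)}n$ for edge costs and $k^3\log^{O(1)}n$ for vertex costs. This settles the open problem of obtaining a $\mathrm{poly}(k,\log n)$ ratio online. It also improves the dependence on $k$ in the best offline approximations, including the $O(k^3\log n)$ bound of Chuzhoy and Khanna from 2009.

## 1. Introduction

We are given a simple undirected graph with $n$ vertices and nonnegative costs. Requests $(s,t,r)$ with $r\le k$ arrive one at a time. After each request we must irrevocably buy vertices and edges so that the bought subgraph contains $r$ internally vertex-disjoint $s$–$t$ paths. Each request is feasible, and the sequence is fixed in advance (the adversary is oblivious). We write OPT for the offline optimum, and $\tilde O$ hides factors $\log^{O(1)}n$.

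**Previous online results.** The case $k=1$ is Steiner forest. It has ratio $O(\log n)$ for edge costs [BC]. For vertex costs, Borst, Eliáš and Venzin [BEV] obtained the nearly optimal ratio $O(\log^2 n)$, following [NPS, HLP]. For *edge*-disjoint paths and edge costs, Gupta, Krishnaswamy and Ravi [GKR] obtained $O(k\log^3 n)$.

Much less is known for vertex-disjoint paths, and the following results are all for edge costs. Naor, Panigrahi and Singh [NPS] gave a single-source algorithm that meets a $1/(2+\epsilon)$ fraction of the requirement. Long, Mahabadi and Tarnawski [LMT] recently handled $k=2$, as well as augmentation of a $k$-connected graph by one unit. They call a polynomial-time $\mathrm{poly}(k,\log n)$-competitive algorithm for general VC-SNDP "a central open problem".

**Previous offline results.** The best known ratio for edge costs is $O(k^3\log n)$, by Chuzhoy and Khanna [CK]. For vertex costs, their reduction and the $O(k\log n)$-approximation for element connectivity give $O(k^4\log^2 n)$ [Nut, CEV]. The problem is $k^{\Omega(1)}$-hard to approximate [CCK], and no online algorithm has a polylogarithmic ratio independent of $k$ [LMT].

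**Theorem 1.** *Online VC-SNDP has a randomized algorithm that runs in expected polynomial time, always satisfies every request in full, and has expected cost*

* *(a) $\tilde O(k^2)\cdot\mathrm{OPT}$ when costs are on edges;*
* *(b) $\tilde O(k^3)\cdot\mathrm{OPT}$ when costs are on vertices and edges.*

The hidden power of $\log n$ is large (about 30) and has not been optimized. The offline improvements therefore apply once $k$ exceeds a fixed power of $\log n$.

**Approach.** We round an online fractional solution $x$ of cost $c(x)$. At each length scale $\rho$ we designate $\tilde O(k)\,c(x)/\rho$ vertices. Whenever a small separator violates a request, we buy $3k$ disjoint paths that bypass it and join designated vertices of a single scale. Two things must be proved.

First, there are few such purchases, although paths bought at different times may overlap arbitrarily. We prove this using transcendence degree as a potential (Section 3).

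Second, a cheap purchase always exists. The obstacle is that the fractional paths may all start at a few vertices, so they need not contain a large disjoint family. A hierarchy of hubs (Section 4) lets us either bypass these vertices or connect to them in advance.

Charging purchases to mergers at each scale goes back to [BC]. The sampled vertices play the role of the facilities in [HLP, BEV] and the sampled vertices in [KLLY]. As in [BEV], we control adaptive choices by a union bound over a family fixed in advance. We also use the classical link between generic matrices and disjoint paths [Lin], and the logarithmic method [BS]. The hub hierarchy is similar in spirit to that of [DP].

## 2. Reduction to rounding

Call an instance $G=(V,E)$ *normalized* if it has $n\ge k$ vertices with integer costs $1\le c_v\le n$, its edges are free, and the ends of a request are never adjacent. A solution is a vertex set $H$, standing for the induced graph $G[H]$. The *length* of a walk is the total cost of its vertices. We ignore repeated requests, so there are at most $n^3$ requests. Write $c(x)=\sum_v c_vx_v$.

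**Lemma 2.** *On a normalized instance, a deterministic polynomial-time online algorithm maintains a nondecreasing vector $x\in[n^{-2},1]^V$ whose entries are powers of two, with $c(x)=O(\log n)\,\mathrm{OPT}$. After request $(s,t,r)$ we have $x_s=x_t=1$. Moreover, for every $F\subseteq V\setminus\{s,t\}$ with $|F|<r$, the graph $G-F$ has a unit $s$–$t$ flow with vertex capacities $x$.*

*Proof.* We use the multiplicative update of [AAABN]. Start with $x_v=n^{-2}$. On a request, set $x_s=x_t=1$. While some $s$–$t$ vertex separator $K$ has $x(K)<r$, replace $x_v$ by $\min\{1,(1+1/c_v)x_v\}$ for all $v\in K$.

Consider one update. Let $K'=\{v\in K:x_v<1\}$ and $d=r-|K\setminus K'|$. The cost rises by at most $x(K')<d$, while the optimum contains at least $d$ vertices of $K'$. A vertex $v$ belongs to $K'$ in only $O(c_v\log n)$ updates. This bounds both the cost and the number of updates.

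At the end, $x(K\setminus F)\ge r-|F|\ge1$ for every separator $K$, which gives the flow. Output $x$ rounded up to powers of two. ∎

**Theorem 3.** *On a normalized instance, the vector of Lemma 2 can be rounded online, in expected polynomial time, to a feasible solution of expected cost $\tilde O(k^3)\,c(x)$. If all costs equal $1$, the expected cost is $\tilde O(k^2)\,c(x)$.*

*Proof of Theorem 1 from Theorem 3.* Requests that can be met at zero cost are met that way. Let $N$ be the number of vertices plus edges. Keep a guess $\beta$ for OPT, initially the smallest positive cost. Delete everything that costs more than $\beta$, and replace every other cost $c$ by $\lfloor cN/\beta\rfloor+1$.

In case (b), subdivide each edge once and move its cost to the new vertex. In case (a), subdivide an edge of new cost $c'$ by $c'$ vertices of cost $1$; then all vertices have cost $1$. After padding with isolated vertices, the instance is normalized. A solution of normalized cost $\gamma$ gives an original solution of cost at most $\gamma\beta/N$.

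If $\mathrm{OPT}\le\beta$, the normalized optimum is at most $2N$, so $c(x)=O(N\log N)$. If a request is infeasible or this bound fails, double $\beta$ and restart, replaying the requests. Otherwise pass $x$ to Theorem 3. The guesses are deterministic and never exceed $2\,\mathrm{OPT}$, and the cost bounds for successive guesses form a geometric series. If $k$ is unknown, it can be guessed by doubling in the same way. ∎

The rest of the paper proves Theorem 3. For a sufficiently large absolute constant $C$, put

$$
\ell=\lceil C\log_2 n\rceil,\quad \Lambda=100\ell^2,\quad \varepsilon=\frac1{100\ell^3},\quad L=\frac{\ell^2\Lambda}{\varepsilon},\quad m=\frac{6kL}{\varepsilon},\quad \Gamma=\frac{\ell}{\varepsilon^2}.
$$

Thus $m=\tilde O(k)$, while $\ell,\Lambda,1/\varepsilon,L,\Gamma$ are polylogarithmic.

## 3. Small separators can be bypassed only a few times

A *separation* $(A,F,B)$ of a graph is a partition of its vertices with no edge between $A$ and $B$.

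Fix $W\subseteq V$ and an integer $\mu\ge1$. A *$\mu$-fan out of $A$* consists of $3k$ vertex-disjoint paths that end in $W\setminus A$, together with a *root* for each path. The root is a vertex of $W\cap A$ adjacent to the path's first vertex, and no vertex is the root of more than $\mu$ paths. A path may be a single vertex. In particular, $3k$ disjoint paths from $W\cap A$ to $W\setminus A$ give a $1$-fan, by turning their first vertices into roots.

**Lemma 4.** *Let a graph on $V$ and a set $W\subseteq V$ both grow over time. Suppose the following happens $N$ times: the current graph has a separation $(A,F,B)$ with $|F|\le k$, and edges are then added so that it contains a $\mu$-fan out of $A$ for the current $W$. Then $N\le14\mu|W|$ for the final $W$.*

*Proof.* For each orientation $(u,v)$ of each edge, introduce variables $X_{u,v}$ and $Y_{(u,1),v},\dots,Y_{(u,\mu),v}$. Given a set $D$ of *active* variables, set all others to zero and define

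$$R=Y(I-X)^{-1}.$$

This matrix has $\mu$ rows and one column for each vertex. As a formal power series, its entry $((u,a),v)$ is a sum over the $u$–$v$ walks with at least one edge.

Let $P$ be a $|V|\times3k$ matrix and $Q$ a $(3+\mu)k\times\mu|V|$ matrix of further indeterminates, and let $\mathbb K=\mathbb Q(P,Q)$. A vertex set used as a subscript selects the rows or columns belonging to its vertices *in $W$*.

Let $\mathcal R(D,W)$ be the $\mathbb K$-algebra generated by the entries of

$$R_{W,W}P_W\qquad\text{and}\qquad Q_WR_{W,W}.$$

Let $\Psi(D,W)$ be its transcendence degree over $\mathbb K$. Counting generators gives $0\le\Psi\le7\mu k|W|$.

*Enlarging $W$ does not decrease $\Psi$.* In characteristic zero, $\Psi$ is the rank of the Jacobian of the generators with respect to $D$. Let $W\subseteq W'$. In the Jacobian for $W'$, set to zero the entries of $P$ and $Q$ that belong to $W'\setminus W$. This cannot increase the rank, and the result contains the Jacobian for $W$.

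*Activating a variable $z$ does not decrease $\Psi$.* All denominators are powers of $\det(I-X)$, which has constant term $1$. So setting $z=0$ defines a surjection $\mathcal R(D\cup\{z\},W)\to\mathcal R(D,W)$ of finitely generated domains. Such a surjection cannot increase transcendence degree. It strictly decreases it if its kernel is nonzero.

*Each of the $N$ events raises $\Psi$ by at least $k/2$.* Put $\bar A=F\cup B$ and $f=\mu|F\cap W|$. Consider

$$
\begin{aligned}
M_0&=Q_A(R_{A,W}P_W)-(Q_WR_{W,A})P_A\\
&=Q_AR_{A,\bar A}P_{\bar A}-Q_BR_{B,A}P_A-Q_FR_{F,A}P_A,
\end{aligned}
$$

and let $M=[\,M_0\mid Q_F\,]$. By the first expression, all entries of $M$ lie in $\mathcal R(D,W)$.

Suppose the active variables are those of the graph before the event. Every walk from $A$ to $\bar A$, or from $B$ to $A$, visits $F$. Splitting at the first visit factors each of $R_{A,\bar A}$ and $R_{B,A}$ through $|F|$ coordinates. Hence both have rank at most $k$, and the second expression gives $\operatorname{rank}M\le2k+f$.

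After the event, $\operatorname{rank}M\ge3k+f$. To see this, specialize the indeterminates as follows, setting all unmentioned entries to zero.

* Set $X_{u,v}=1$ on the forward arcs of the fan's paths. Then $X$ is nilpotent.
* Give each path its own row of $Y$ among the $\mu$ rows of its root. Put a $1$ in that row at the path's first vertex.
* Let $Q_A$ select these rows into the first $3k$ coordinates, and let $P_{\bar A}$ select the paths' last vertices in the same order.
* Let $Q_F$ be the identity on the next $f$ coordinates.

Since the paths are disjoint, $M$ now contains an identity matrix of order $3k+f$.

Activate the new variables one at a time. Each changes $R$ by a matrix of rank at most $1$, and hence changes $M$ by a matrix of rank at most $2$. So at least $k/2$ activations increase the rank of $M$. For each such variable $z$, some minor of $M$ is nonzero but vanishes at $z=0$. This minor lies in the kernel of the surjection above, so $\Psi$ increases.

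Therefore $Nk/2\le7\mu k|W|$. ∎

## 4. Gathering mass at hubs

An *atom* is a mass in $(0,1]$ located at a vertex. Fix a radius $\rho$ and a set $U\subseteq V$. An atom *sees* a vertex $y$ if there is a path of length at most $\rho$ from its location to $y$ that has no vertex in $U\setminus\{y\}$. We fix one such path and call it the atom's *leg* to $y$.

**Lemma 5.** *Given $\rho$ and atoms of total mass $M$, one can find in expected polynomial time a set $U$ of* hubs *and a partition of the atoms into* addressed *and* loose *atoms such that:*

1. *$|U|\le M/(3\ell)$.*
2. *Each addressed atom has an* address*, a walk of length at most $2\rho$ from its location to a hub. Every vertex lies on the addresses of atoms of total mass at most $\Lambda$.*
3. *Every vertex outside $U$ is seen by loose atoms of total mass at most $\Lambda$.*

*Proof.* Put $h=24\ell$. We maintain vertex-disjoint paths of length at most $\rho$, called *rails*, and attach atoms to their vertices. Initially there are no rails and all atoms are loose. A vertex is *full* once mass at least $h$ is attached to it. During the construction, seeing is defined relative to the set of full vertices.

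Repeat the first applicable step until neither applies.

* **Step A.** Suppose a loose atom, of mass $w$, sees a rail vertex that is not full. Follow the leg to its first rail vertex $y$, which is also not full. Attach the atom to $y$; it is no longer loose. With probability $w/h$, make the part of this path before $y$ a new rail, if it is nonempty.
* **Step B.** Suppose a vertex on no rail is seen by loose atoms of total mass at least $h$. Make it a one-vertex rail.

At most $M/h$ vertices become full. After a Step B, and before the next one or termination, either a new vertex becomes full or all atoms that saw the new rail get attached. So Step B occurs at most $2M/h$ times. By Markov's inequality, with probability at least $3/4$, Step A creates at most $4M/h$ rails.

Fix a vertex $v$, and consider the atoms whose Step A path contains $v$ before its last vertex. Each puts $v$ on a rail with probability $w/h$, using a fresh coin, and after that there are no more such atoms. Their total mass therefore exceeds $h\ln(4n)+1$ with probability at most $1/(4n)$. With probability at least $1/2$, this load bound holds at every vertex and there are at most $6M/h$ rails. Repeat the construction until both hold.

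Each vertex has attached mass less than $h+1$. Scan each rail and cut it into segments, closing a segment as soon as its attached mass reaches $h$. There are at most $7M/h$ segments, each with attached mass less than $2h+1$. Let $U$ consist of the full vertices and one vertex from each segment. Then $|U|\le8M/h$, which is (1).

The address of an attached atom is its Step A path, continued along its segment to the chosen vertex. The load at any vertex is at most $h\ln(4n)+2h+2\le\Lambda$, which gives (2).

Seeing relative to $U$ implies seeing relative to the full vertices, and a vertex outside $U$ is not full. Since neither step applies at termination, (3) follows. ∎

Call a loose atom *poor* if it sees fewer than $m$ hubs.

## 5. The algorithm

### Samples

For each *scale* $j=0,\dots,\lceil2\log_2n\rceil$, define

$$\sigma_j(v)=mx_v\min\{1,4c_v/2^j\},\qquad p_j(v)=\min\{1,\Gamma\sigma_j(v)\}.$$

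At the start, draw independent uniform thresholds $\tau_v\in[0,1]$. Let $Z_j=\{v:\tau_v\le p_j(v)\}$. These sets grow over time, and $Z_j\subseteq Z_{j-1}$.

### Hubs

For each scale $j\ge1$ we keep lists of atoms at *levels* $i=0,1,\dots$, with radii $\rho_{j,i}=3^{i+1}2^j$. Initially, and whenever $x_v$ changes, append to level $0$ an atom at $v$ of mass $\min\{1,\sigma_j(v)\}$.

A *block* is a dyadic interval $(q2^e,(q+1)2^e]$ of positions in a list, where $q,e\ge0$ are integers. As soon as a block at level $i$ is complete, apply Lemma 5 to it with radius $\rho_{j,i}$, and add its hubs to a set $U_{j,i+1}$. When a vertex first enters $U_{j,i+1}$, append to level $i+1$ an atom of mass $1$ at that vertex. None of this depends on the thresholds $\tau$.

Each atom lies in at most $\ell$ completed blocks. By Lemma 5(1), the total mass drops by a factor of at least $3$ from each level to the next. Level $0$ has $O(n\log n)$ atoms, so only levels $i<\ell$ are nonempty. At any time, the maximal completed blocks of a list partition it. We call them *current*; there are at most $\ell$ of them.

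Define

$$W_{j,0}=Z_{j-1}\cup U_{j,1},\qquad W_{j,i}=U_{j,i}\cup U_{j,i+1}\quad(1\le i<\ell),\qquad W_j^*=Z_j\cup\bigcup_{i\ge1} U_{j,i}.$$

### Serving a request $(s,t,r)$

Let $H$ be the set of bought vertices.

1. Update $x$, the samples and the hubs. Buy $Z_0$. It contains every $v$ with $mx_v\ge1$, including $s$ and $t$.
2. In every completed block, buy the legs from each poor atom to all hubs of that block that it sees. At level $0$ of scale $j$, do this only for atoms located in $Z_j$.
3. While some $F\subseteq H\setminus\{s,t\}$ with $|F|<r$ separates $s$ from $t$ in $G[H]$, let $A$ be the component of $s$ in $G[H]-F$, let $B=V\setminus(A\cup F)$, and make any one of the following moves.
   * **Linkage move at $(j,i)$.** Buy $3k$ disjoint paths from $W_{j,i}\cap A$ to $W_{j,i}\setminus A$, at additional cost at most $9k\ell\rho_{j,i}$.
   * **Fan move at $j$.** Buy a $3k$-fan out of $A$ or out of $B$, for the set $W_j^*$ and with roots in $H$, at additional cost at most $3k\ell2^j$.

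   If all costs equal $1$, only linkage moves are allowed. If no move exists, buy all of $V$.

Each move can be sought by a minimum-cost flow computation. When the loop ends, Menger's theorem shows that the request is satisfied.

**Proposition 6.** *With probability at least $1-n^{-2}$, an allowed move exists every time the algorithm looks for one.*

*Proof of Theorem 3 from Proposition 6.* All quantities below have their final values. We have $\sum_v\sigma_j(v)\le4m\,c(x)/2^j$, and $x_v$ at least doubles whenever it changes. Hence

$$\mathbb E\,c(Z_0)\le\Gamma m\,c(x),\qquad \mathbb E|Z_j|\le\frac{4\Gamma m\,c(x)}{2^j},\qquad |U_{j,i}|\le\frac{8m\,c(x)}{3^i2^j}.$$

So both $\rho_{j,i}\,\mathbb E|W_{j,i}|$ and $2^j\,\mathbb E|W_j^*|$ are $\tilde O(k)\,c(x)$.

An atom that buys legs at $(j,i)$ is located in $W_{j,i}$. Each vertex carries at most $\ell$ atoms of that list, and each atom lies in at most $\ell$ blocks. These legs therefore cost at most $\ell^2m\rho_{j,i}|W_{j,i}|$, which is $\tilde O(k^2)\,c(x)$ in expectation.

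Apply Lemma 4 to the graph on $V$ whose edges are those of $G[H]$. With $\mu=1$, it shows that there are at most $14|W_{j,i}|$ linkage moves at $(j,i)$. They cost $\tilde O(k^2)\,c(x)$ in expectation. With $\mu=3k$, it shows that there are at most $42k|W_j^*|$ fan moves at $j$. They cost $\tilde O(k^3)\,c(x)$ in expectation. In particular, the number of moves is polynomial.

There are at most $\ell^2$ pairs $(j,i)$. Buying all of $V$ contributes at most $n^2\cdot n^{-2}\le c(x)$ to the expectation. Summing proves both bounds. ∎

## 6. A move always exists

We now prove Proposition 6. We take fractional paths from $A$ to $B$ and show, scale by scale, that if no move exists then most sampled vertices near either end lie on the side of that end. At the largest scale the two statements contradict each other.

Condition on all coins used in Lemma 5. For each request, the vector $x$ and all blocks, hubs, addresses and legs are then fixed. Only $\tau$ remains random.

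### 6.1 Ear systems

An *$(F,S,T)$-system* is a weighted family of $S$–$T$ paths in $G-F$, called *ears*, such that:

* the total weight is $m$;
* every ear has an interior vertex;
* each vertex $v$ is interior to ears of total weight at most $\min\{L,mx_v\}$.

There may be exponentially many possible sides $A$. The next lemma replaces $A$ by two small sets, which makes a union bound possible.

**Lemma 7.** *For every separation $(A,F,B)$ arising in step 3, there is an $(F,S,T)$-system with $S\subseteq A$, $T\subseteq B$, $|S|,|T|\le2m/L$, and $mx_v\ge1$ for all $v\in S\cup T$.*

*Proof.* By Lemma 2, $G-F$ has an acyclic $s$–$t$ flow of value $m$ with vertex capacities $mx$. Decompose it into weighted paths. Start with $S=\{s\}$ and $T=\{t\}$.

Scan the vertices in topological order. If $v\in B$ lies on current paths of total weight at least $L$, truncate these paths to end at $v$, and add $v$ to $T$. Afterwards every vertex of $B$ is interior to weight less than $L$.

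Now scan in reverse order. If $v$ is interior to current paths of total weight at least $L$, truncate these paths to start at $v$, and add $v$ to $S$. By the first scan, any such $v$ lies in $A$.

Each scan truncates each path at most once, so $|S|,|T|\le m/L+1\le2m/L$. The load bounds hold by construction. Every vertex of $S\cup T$ has $mx_v\ge1$ and is therefore bought. Hence no edge joins $S$ to $T$, and every path has an interior vertex. ∎

For every request and every triple $(F,S,T)$ with $|F|\le k$ and $|S|,|T|\le2m/L$ that admits a system, fix one system **without looking at $\tau$**.

Let $\lambda(\pi)$ be the length of the interior of an ear $\pi$. For some scale $J$, the ears with $2^{J-1}<\lambda(\pi)\le2^J$ have total weight at least $m/\ell$. Keep only these ears.

The constructions in Sections 6.2 and 6.3 are made twice for each fixed system: *forward*, with ears oriented from $S$ to $T$, and *backward*, with ears oriented from $T$ to $S$.

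### 6.2 Items

An *item* consists of an ear $\pi$, a uniform number $\xi\in(0,1]$, and independent random choices for use in rule R3 below. Let $\nu$ be the measure on items obtained by weighting each ear by its weight in the system. The set $\Omega$ of all items satisfies $m/\ell\le\nu(\Omega)\le m$.

Let $a$ denote the first vertex of the item's ear. Lay out the interior vertices in order along $(0,\lambda(\pi)]$, giving each $v$ an interval of length $c_v$. For $0\le j\le J$, let $v_j$ be the vertex covering the point $\xi\min\{2^j,\lambda(\pi)\}$.

Thus $v_0$ is the neighbor of $a$ on the ear, and $v_J$ has the same distribution in both orientations. The load bound on ears gives

$$\nu(v_0=v)\le\sigma_0(v),\qquad \nu\big(v\in\{v_{j-1},v_j\}\big)\le\sigma_j(v)\quad(1\le j\le J).\tag{1}$$

For the second bound, note that on a given ear each of $v_{j-1}$ and $v_j$ equals $v$ with probability at most $c_v/2^{j-1}$.

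Define the *sampled measure*

$$\nu_j(\mathcal E)=\sum_{v\in Z_j}\frac{\nu(\mathcal E\cap\{v_j=v\})}{p_j(v)}.$$

For a fixed set $\mathcal E$ of items, this is a sum of independent terms with total mean $\nu(\mathcal E)\le m$. By (1), every term that is not deterministic lies in $[0,1/\Gamma]$. Bernstein's inequality gives

$$\Pr\big[\,|\nu_j(\mathcal E)-\nu(\mathcal E)|>\varepsilon m\,\big]\le2e^{-\varepsilon^2\Gamma m/3}=2e^{-\ell m/3}.\tag{2}$$

### 6.3 Routing items through the hubs

Fix $1\le j\le J$, and write $\theta=2^j$ and $\rho_i=\rho_{j,i}$. Classify the items as follows.

* An item is *idle* if $v_{j-1}=v_j$ and this vertex costs more than $\theta$.
* Otherwise it is *direct* if $c_a>\theta$.
* Otherwise it *travels*. It starts at $z_0=v_j$ if $c_{v_j}\le\theta$, and at $z_0=v_{j-1}$ if not.

If all costs equal $1$, every item travels and has $z_0=v_j$.

The interior vertices before $v_j$ cost at most $\theta$ in total. So for a travelling item, the part of the ear from $a$ to $z_0$ has length at most $3\theta=\rho_0$. This is the item's initial *history*. Every address or leg it follows is appended to its history.

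We process levels $i=0,1,\dots$ in order. An item that reaches level $i$ has a position $z_i$.

* **R1.** If the items at level $i$ with position $z$ have $\nu$-measure greater than $1$, they all stop there and are called *crowded*.

Otherwise let $\alpha$ be the latest level-$i$ atom at $z$. The items at $z$ have measure at most the mass of $\alpha$; for $i=0$ this uses (1). Apply the following rules using the current block containing $\alpha$, whose hub set we call $U$.

* **R2.** If $\alpha$ is addressed, follow its address to a hub $z_{i+1}$.
* **R3.** If $\alpha$ is loose and not poor, choose $z_{i+1}$ uniformly among the hubs it sees, and follow the leg to it.
* **R4.** If $\alpha$ is poor, scan the history backwards from $z_i$, inclusive, for the first vertex $y\in U$. If there is none, the item stops and is *lost*. If $y=a$, it stops at $z_i$ and is *home*. Otherwise it follows the leg to $z_{i+1}=y$.

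Each step adds at most $2\rho_i$ to the history. By induction, the history at level $i$ has length at most $\rho_i$. Thus in R4 the atom does see $y$, and for a lost item it sees $a\notin U$. Only levels below $\ell$ contain atoms, so every travelling item ends up crowded, lost or home.

The *trace* of an item consists of the interior of its ear and all vertices on the addresses and legs it follows. For a home item, it also includes the leg from its final atom to $a$, without the last vertex $a$.

**Lemma 8.** *Every vertex lies in the traces of items of $\nu$-measure at most $2L$. The lost items have $\nu$-measure at most $2\varepsilon m$.*

*Proof.* Fix a vertex $v$. Ear interiors contribute at most $L$.

For each level and current block, addresses contribute at most $\Lambda$, by Lemma 5(2). If $v$ is a non-final vertex of a leg, then $v\notin U$ and the leg's loose atom sees $v$. Such occurrences contribute at most another $\Lambda$, by Lemma 5(3).

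Final vertices of legs in R3 contribute at most $m\cdot(1/m)=1$ per level. The final vertex of a leg followed in R4 is on the history and differs from $a$, so it was already in the trace. The total is at most $L+\ell(2\ell\Lambda+1)\le2L$.

For each level, current block and first vertex $a$, the lost items have measure at most $\Lambda$, again by Lemma 5(3). Summing gives at most $\ell^2\Lambda\cdot2m/L=2\varepsilon m$. ∎

### 6.4 The good event

Let $Y$ be the set of vertices at which crowded items stop. More than one unit of measure stops at each, so $|Y|\le m$. Consider the following sets of items, none of which depends on $\tau$:

* the lost items;
* for each $K\subseteq V$ with $|K|\le3k$, the items whose trace meets $K$;
* for each $Y'\subseteq Y$, the set $\mathcal E(Y')$ of crowded items that stop in $Y'$.

The *good event* is that, for every request, fixed system, orientation and scale $1\le j\le J$, both $\nu_{j-1}$ and $\nu_j$ are within $\varepsilon m$ of $\nu$ on all these sets. We also require $|\nu_J(\Omega)-\nu(\Omega)|\le\varepsilon m$ for every fixed system.

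There are $n^{O(m)}$ conditions, with an absolute constant in the exponent. By (2), the good event has probability at least $1-n^{-2}$ when $C$ is large enough. Assume from now on that it holds.

Since $3k\cdot2L=\varepsilon m$, Lemma 8 gives

$$\nu_b(\text{trace meets }K)\le2\varepsilon m\qquad\text{for }b\in\{j-1,j\}\text{ and }|K|\le3k.\tag{3}$$

**Lemma 9.** *Let $b\in\{j-1,j\}$, let $V_1,V_2\subseteq V$, and let $\mathcal E$ be a set of items with $\nu_b(\mathcal E)>4\varepsilon m$. Suppose the trace of every item of $\mathcal E$ with $v_b\in Z_b$ contains a $V_1$–$V_2$ walk whose unbought vertices cost at most $\rho$. Then there are $3k$ disjoint $V_1$–$V_2$ paths whose unbought vertices cost at most $3k\ell\rho$ in total.*

*Proof.* Draw $3k\ell$ independent items from $\mathcal E$ in proportion to $\nu_b$. By (3), a fixed set of at most $3k$ vertices meets all their walks with probability at most $2^{-3k\ell}$. There are at most $(n+1)^{3k}$ such sets, so for some outcome none of them meets all the walks. Apply Menger's theorem to the union of these walks. ∎

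The proof uses only (3), so $\mathcal E$, $V_1$ and $V_2$ may depend on $\tau$.

### 6.5 The contradiction

Suppose no allowed move exists for some separation $(A,F,B)$ in step 3. Take $S,T$ from Lemma 7, and use the system fixed for $(F,S,T)$.

In the forward orientation, call a vertex *wrong* if it is outside $A$. In the backward orientation, call it *wrong* if it is in $A$. The first vertex $a$ of an ear is never wrong. Put

$$w_j=\nu_j(v_j\text{ is wrong}).$$

If $v_0\in Z_0$, then $a$ and $v_0$ are adjacent bought vertices outside $F$. Hence $w_0=0$. We claim that, in either orientation,

$$w_j\le w_{j-1}+23\ell\varepsilon m\qquad(1\le j\le J).\tag{4}$$

**Links.** Fix $b\in\{j-1,j\}$ and a travelling item with $v_b\in Z_b$. Define its *links* as follows.

* If it reaches level $1$, link $0$ goes from $v_b$ along the ear to $z_0$, and then follows the item's step to $z_1$.
* If it is crowded at level $0$, link $0$ goes from $v_b$ along the ear to $z_0$. Here $\sigma_j(z_0)>1$ by (1), so $z_0\in Z_j$.
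* For $i\ge1$, link $i$ is its step from $z_i$ to $z_{i+1}$, if it makes one.

Link $i$ lies in the trace and has both ends in $W_{j,i}$. Its unbought vertices cost at most $3\rho_i$. For $i=0$ this holds because $v_b$ is bought, and the rest of the ear portion costs at most $2\theta$.

Call a link *bad* if exactly one of its ends is in $A$. Since no linkage move exists, Lemma 9 shows that the items whose link $i$ is bad have $\nu_b$-measure at most $4\varepsilon m$. Therefore

$$\nu_b(\text{some link is bad})\le4\ell\varepsilon m.\tag{5}$$

We now bound the contribution of each kind of item to $w_j$.

**Idle items.** Here $v_j=v_{j-1}$, and $p_j=p_{j-1}$ at this vertex. These items contribute equally to $w_j$ and $w_{j-1}$.

**Lost items.** They contribute at most $3\varepsilon m$, by Lemma 8 and the good event.

**Home items with $z_0=v_j$.** Consider such an item with $v_j\in Z_j$. Its final atom is poor, and either has level at least $1$ or is located in $Z_j$. So step 2 bought its leg to $a$.

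If the trace avoids $F$, this leg lies in $G[H]-F$, and the item's final position is not wrong. If in addition no link is bad, then $v_j$ is not wrong. By (3) and (5), these items contribute at most $(4\ell+2)\varepsilon m$.

**Direct items and the remaining home items.** There are none if all costs equal $1$. Otherwise fan moves are allowed.

For these items, $a\in W_j^*\cap H$. Indeed, for a home item $a$ is a hub, and for a direct item $\sigma_j(a)=mx_a\ge1$, so $a\in Z_j$. If $v_j\in Z_j$ is wrong, the part of the ear from $v_0$ to $v_j$ runs from a neighbor of $a$ to a vertex of $W_j^*$ on the other side. It lies in the trace, and its unbought vertices cost at most $\theta$.

If these items contributed more than $4\varepsilon m$, Lemma 9 would give a fan move: out of $A$ in the forward orientation, and out of $B$ in the backward one. So they contribute at most $4\varepsilon m$.

**Crowded items.** Let $Y'$ be the set of wrong vertices of $Y$. For a crowded item with $v_b\in Z_b$ and no bad link, $v_b$ is wrong exactly when the item stops in $Y'$. Using (5) for both values of $b$, and the good event for $\mathcal E(Y')$, we get

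$$
\begin{aligned}
\nu_j(\text{crowded},\ v_j\text{ wrong})
&\le\nu_j(\mathcal E(Y'))+4\ell\varepsilon m\\
&\le\nu_{j-1}(\mathcal E(Y'))+(4\ell+2)\varepsilon m\\
&\le\nu_{j-1}(\text{crowded},\ v_{j-1}\text{ wrong})+(8\ell+2)\varepsilon m.
\end{aligned}
$$

Adding the five cases gives $w_j\le w_{j-1}+(12\ell+11)\varepsilon m$, which proves (4).

Since $J\le\ell$, we obtain $w_J\le23\ell^2\varepsilon m=0.23\,m/\ell$ in each orientation. But $v_J$ has the same distribution in both orientations, and each vertex is wrong in exactly one of them. So the two values of $w_J$ sum to

$$\nu_J(\Omega)\ge m/\ell-\varepsilon m\ge0.99\,m/\ell.$$

This contradiction proves Proposition 6, and with it Theorems 3 and 1. ∎

## 7. Edge connectivity with vertex costs

Theorem 1 also extends online node-weighted Steiner forest to higher *edge* connectivity.

**Corollary 10.** *With vertex and edge costs, and requests for at most $k$ edge-disjoint paths, there is an $\tilde O(k^4)$-competitive randomized online algorithm running in expected polynomial time.*

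*Proof.* Subdivide every edge, moving its cost to the new vertex. Replace each original vertex by $k$ copies with the same cost and neighbors, and place each request on the first copies of its ends.

A family of $r\le k$ edge-disjoint paths lifts to internally disjoint paths, by letting the $i$-th path use the $i$-th copies internally. So the optimum grows by a factor of at most $k$. Conversely, internally disjoint paths use distinct subdivision vertices, so they project to edge-disjoint walks at no greater cost. Apply Theorem 1(b). ∎
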